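# The Latency of Las Vegas Byzantine Agreement: Tight Bounds for Static Corruption

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study asynchronous Byzantine agreement among $n$ processes in the full-information model, when the $f$ faulty processes are chosen before the execution begins. Kapron, Kempe, King, Saia and Sanwalani achieved polylogarithmic latency in this setting, but their protocol may deadlock or err. We show that for protocols that are correct and terminate with probability 1, the optimal expected latency is
$$\tilde\Theta\left(1+f^3/n^2\right)$$
for every $f\le n/\log^7 n$. The lower bound holds for all $f<n/3$. Polylogarithmic latency is therefore possible exactly when $f=\tilde O(n^{2/3})$, and linear resilience requires latency $\Omega(n/\log n)$.

Adaptive corruption is known to force latency $\tilde\Omega(f^2/n)$, so the two adversaries are polynomially separated. Our protocol builds on the work of Canonne, Hopkins, Li, Liu and Narayanan on robust mean testing.

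## 1 Introduction

In Byzantine agreement, each of $n$ processes holds an input in $\{-1,1\}$, and an adversary controls up to $f=\varepsilon n$ of them. The others must decide on a common value that one of them holds. We work in the asynchronous full-information model, where the adversary schedules all messages and nothing is secret.

Randomness is necessary here [FLP85], and Ben-Or's protocol takes constant expected time when $f=O(\sqrt n)$ [Ben83]. For larger $f$, Kapron et al. [KKKSS10] obtained polylogarithmic time by assuming that the faulty set is fixed in advance and electing a small committee. With small probability the committee is bad, and the protocol can hang. Restarting does not repair this, because a silent committee looks the same as a slow one.

> **Main Question:** *How fast can agreement be reached with probability 1 when the faulty set is fixed in advance? Is it faster than against an adversary that corrupts during the execution?*

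Canonne et al. [CHLLN23] resolved a similar question for testing a Gaussian mean. Their key idea is that an adversary who commits early cannot correlate with later randomness, and that its remaining influence can be filtered out. We use this idea to answer the question above.

### 1.1 Types of Adversaries

Processes have fair coins and authenticated point-to-point channels, but no clocks. The adversary is computationally unbounded, sees all states and past coin flips, and controls the *bad* processes. The other processes are *good*.

We measure time in the standard way, as in [HPZ24]. All processes start at time 0, local computation is instantaneous, and the adversary gives every message between good processes a delay in $[0,1]$. Only finitely many events occur in bounded time. The *latency* is the time by which all good processes have decided.

**Definition 1.1.** A *static* adversary chooses at most $f$ bad processes before the execution. An *adaptive* adversary chooses them during the execution, and may replace their undelivered messages. Both schedule messages adaptively.

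**Definition 1.2.** A protocol is *Las Vegas* against a class of adversaries if, against each of them and with probability 1, all good processes decide the same value and that value is the input of a good process.

### 1.2 Our Results

**Theorem 1.3 (Upper bound; Section 4).** For large $n$ and $f\le n/\log_2^7 n$, there is a Las Vegas protocol against static adversaries with expected latency $O((1+f^3/n^2)\log^{20}n)$.

**Theorem 1.4 (Lower bound; Section 5).** There is a constant $c>0$ such that the following holds for all $f<n/3$. For every Las Vegas protocol against static adversaries, some input and static adversary force latency at least $\lfloor cf^3/(n^2\ln n)\rfloor$ with probability at least $1/2$.

For the comparison with adaptive corruption we use a recent result.

**Theorem 1.5 ([Efr26]).** Synchronous agreement against an adaptive full-information adversary needs $\Omega(f^2/(n\log n))$ expected rounds.

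Lockstep executions are allowed in our model, so this also bounds latency. At $f=n^{2/3}$, static corruption costs polylogarithmic time and adaptive corruption costs $\tilde\Omega(n^{1/3})$. At linear resilience, Theorem 1.4 shows that the speed of [KKKSS10] cannot be matched by a Las Vegas protocol.

Our protocol does not cover $n/\log^7n<f<n/3$. It uses fixed bipartite graphs whose existence we prove by counting. We bound latency only, and do not optimize the number of steps or messages.

### 1.3 Related Work

**Static Corruption.** In synchronous networks, $O(\log n)$ expected rounds suffice at linear resilience [BPV06, GPV06]. The closest asynchronous result is [KKKSS10]. To our knowledge, no asynchronous Las Vegas protocol was known to benefit from static corruption, and no superconstant latency lower bound was known for it.

**Adaptive Corruption.** King and Saia [KS16] introduced statistical fraud detection, including a spectral test. They obtained latency $\tilde O(n^{5/2})$ for small constant $\varepsilon$. Huang, Pettie and Zhu [HPZ24] obtained $\tilde O(n^4)$ for every constant $\varepsilon<1/3$. Our epochs resemble their blackboards and the shared coin of [BR91]. Running two coins side by side appears in [AAC10].

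**Lower Bounds.** Aspnes [Asp98] and Attiya and Censor [AC08] bound the number of steps by stopping influential processes. A static adversary can delay those processes too, but the clock cannot advance past a delayed good message. We use their hiding games, the valency arguments of [FLP85, BB98], and the biasing of coin flips from [HK20, Efr26].

**Robust Statistics.** In high dimension, [CHLLN23] prove that robust mean testing costs $d\varepsilon^3/\alpha^4$ samples against oblivious contamination and $d\varepsilon^2/\alpha^4$ against adaptive contamination, up to logarithms. Our filter adapts their spectral filter for $n>d$. Dyadic decompositions were used for online filtering in [KDXL24].

### 1.4 Overview of Techniques

**Filtering.** The protocol runs in epochs, each of which adds up random signs. Regard one process's totals over $m$ epochs as a sample in $\mathbb R^m$. To prevent agreement, the bad samples must offset the sum of the good ones. After the filter of [CHLLN23], $b$ bad samples among $N$ can do so only if $m=\tilde O(b^2/N)$. If everybody flips coins, this gives about $\varepsilon^2n$ epochs.

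**Exploiting Obliviousness.** A static bad set cannot correlate with a freshly drawn committee. The committee needs more than $f$ members to guarantee progress, so we take $N=\Theta(f)$. Then $b=\tilde O(\varepsilon f)$, and $\tilde O(\varepsilon^3n)$ epochs suffice.

This committee is slow. A second committee of polylogarithmic size adds to the same sums, and with high probability it ends each epoch quickly. Progress never depends on it.

**The Lower Bound.** We steer the protocol toward a decision by delaying influential processes and slightly biasing the others. This costs $O(\log n)$ in relative entropy. We stop partway, at a point where all overdue messages can be delivered without settling the outcome, and the clock advances by one unit.

A random static set can implement the biases until a process's likelihood ratio has moved by about $\varepsilon$. That takes relative entropy about $\varepsilon^2$. We can afford to delay $\Theta(f)$ exhausted processes, so the total budget is $\Theta(\varepsilon^2f)=\Theta(\varepsilon^3n)$.

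## 2 Preliminaries and Notation

Let $G$ and $B$ be the good and bad sets, and let $L=\log_2n$. We write $u(S)=\sum_{i\in S}u_i$, and $\mathrm{clip}_a$ for truncation to $[-a,a]$. Matrix norms are operator norms. *High probability* means $1-O(n^{-10})$.

### 2.1 Probabilistic Tools

Let $\sigma_1,\sigma_2,\dots$ be independent fair signs.

**Fact 2.1 (Azuma).** Suppose each $a_k$ is determined before $\sigma_k$ is revealed. The probability that some $j$ has both $|\sum_{k\le j}a_k\sigma_k|\ge y$ and $\sum_{k\le j}a_k^2\le v$ is at most $2e^{-y^2/(2v)}$.

**Fact 2.2 (Erdős–Littlewood–Offord).** If at least $d$ of the fixed numbers $a_k$ are at least $3/4$, and $\theta\ge1$, then $\Pr[|\sum a_k\sigma_k|\le\theta]=O(\theta/\sqrt d)$.

**Fact 2.3 (McDiarmid).** In a product space with at most $n$ coordinates, of two sets at Hamming distance at least $h$, one has probability at most $e^{-h^2/(2n)}$.

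### 2.2 Posts

We use Bracha's reliable broadcast [Bra87], which has the following guarantees for $n>3f$.

- Good processes never deliver different values for the same broadcast.
- If the sender is good, they all deliver its value within 3 time units.
- If one good process delivers, all do so within 2 more units.

Each process broadcasts a numbered sequence of *posts*. A post carries some *items* and a *view*, which is a set of earlier posts. The view must contain the author's previous posts and the view of each of its own members. The protocol specifies, as a function of the view, which items are allowed. Except for inputs and random signs, the view also determines their contents.

A good process *accepts* a delivered post once it has accepted the post's view and checked these rules. A post is *valid* if some good process accepts it. All good processes then accept it within 2 units. From now on, all posts and items mentioned are valid, including those of bad authors.

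A good process uses everything it has accepted as its view. Once it has accepted its own previous post, it posts again in either of two cases:

- some item is allowed, in which case it includes all allowed items;
- it has accepted an item-carrying post outside its previous view.

A post $p$ is *confirmed* in a view $V$ if $V$ contains posts by $n-f$ authors whose views contain $p$. By the second case, a good process's item is confirmed within $O(1)$ time.

**Lemma 2.4.** If $p$ is confirmed in $V$ and $p'$ is confirmed in $V'$, then $p\in V'$ or $p'\in V$.

*Proof.* Some author has a post $q\in V$ whose view contains $p$ and a post $q'\in V'$ whose view contains $p'$. By symmetry, assume $q$ is not later than $q'$. Then $p$ is in the view of $q'$, and hence in $V'$. ∎

### 2.3 Averaging

We use approximate agreement in the style of [DLPSW86]. Each process posts a *proposal*, a vector with entries in $[-n^2,n^2]$, as its round-0 vector. After posting in round $j$, it waits for $n-f$ round-$j$ vectors and posts the mean of exactly $n-f$ of them, chosen by lowest author number. The vectors of round $\lceil7L\rceil$ are *final*.

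**Lemma 2.5.** Final vectors are convex combinations of proposals, and any two are within $n^{-4}$ in each coordinate. Averaging ends $O(L)$ time after all good processes propose.

*Proof.* Two means taken in the same round share at least $n-2f$ terms. Each round therefore multiplies the spread by at most $f/(n-f)\le1/2$. Each round takes $O(1)$ time. ∎

## 3 Reducing to Random Committees

In Sections 3 and 4 we assume $n^{2/3}\le f\le n/L^7$, raising $f$ if necessary. Choose $N\in[8f,16f)$ and $K\in[L^8,2L^8)$, both of the form $n/2^\ell$. Let $b=\lceil C_1L^3\varepsilon f\rceil$ for a large constant $C_1$.

**Theorem 3.1.** There are two elections, for a *slow* and a *fast* committee. The first always ends in $O(L)$ time. With high probability, the second ends in $O(L^2)$ time and:

1. the slow committee has at most $12N$ members, of which at least $N/4$ are good and at most $b$ are bad;
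2. the fast committee has at most $12K$ members, of which at least $K/4$ are good and $O(L^3)$ are bad.

### 3.1 A Single Election Step

**Definition 3.2.** The final vectors of an averaging form an *$(M,a)$-jury* if each of them is a vector $u\in[0,1]^n$ such that $u([n])\le4M$, $u(B)\le a$, and $u_i\ge3/4$ for at least $M/4$ good $i$.

Assume $\sqrt M\le a\le M/L^4$. For a small constant $c_0$, put
$$p=\frac{c_0M}{L^2a^2},\qquad k=\lceil100L/p\rceil=\Theta(L^3a^2/M).$$
For large $n$ we have $p\le1$, $pa\ge1$ and $k\le a$.

Fix $A\in\{0,1\}^{n\times n}$ such that every submatrix with $k$ rows and $w\ge k$ columns has between $pkw/2$ and $2pkw$ ones. A random matrix of density $p$ has this property with positive probability: there are at most $n^{2w}$ submatrices of each shape, and each fails with probability at most $2e^{-pkw/8}$. Two consequences follow.

- **(A1)** If $y\in[0,1]^n$ and $y([n])\le2a$, then fewer than $k$ rows have $(Ay)_i>6pa$. Indeed, the sum over any $k$ rows is at most the number of ones in their $\lceil2a\rceil$ heaviest columns.
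- **(A2)** If $|W|\ge M/4$, then fewer than $k$ rows have fewer than $pM/8$ ones in the columns $W$.

> **Algorithm 1: Elect$(M,a,\ell)$**, for a process $j$ that has accepted its own final vector $u$.
> 1. Post a *ballot* of random signs $\sigma_{jis}$, for $i\in[n]$ and $s\in[\ell]$.
> 2. Wait until the set $J$ of authors of ballots in the view satisfies $u([n]\setminus J)\le a$.
> 3. Give each candidate $i$ the $\ell$ scores $\sum_{j'\in J}A_{ij'}u_{j'}\sigma_{j'is}$.
> 4. Propose the indicator vector of the candidates whose scores are all positive, and average.

**Lemma 3.3.** Let $\ell\ge1$ and $M'=n/2^\ell\ge100k$. Except with probability $n^{-11}$, if the input is an $(M,a)$-jury, then Algorithm 1 takes $O(L)$ time and outputs an $(M',\,4\varepsilon M'+3k)$-jury.

*Proof.* Since $u(B)\le a$, the good ballots suffice for step 2. This gives the time bound.

Let $u^*$ be the first input vector accepted by a good process. It is fixed before any good ballot is drawn. Define ideal scores and a margin by
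$$Y_{is}=\sum_{j\in G}A_{ij}u^*_j\sigma_{jis},\qquad\theta=7pa.$$
A proposer's score differs from $Y_{is}$ by at most $\sum_{j\in B\cup J^c}A_{ij}u_j+n^{-3}$. By (A1), each proposer has all scores within $\theta$ of the ideal ones, except on at most $k$ candidates.

Call $i$ *covered* if at least $pM/8$ good $j$ have $A_{ij}=1$ and $u_j^*\ge3/4$. By (A2), at most $k$ candidates are not covered. For covered $i$, Fact 2.2 gives
$$\Pr[|Y_{is}|\le\theta]=O(\sqrt{c_0}/L)\le1/(4\ell).$$

Call a covered candidate *sure* if all its ideal scores exceed $\theta$, and *possible* if all are at least $-\theta$. The ideal scores are symmetric and independent. So a covered candidate is sure with probability at least $0.75\cdot2^{-\ell}$, and possible with probability at most $1.3\cdot2^{-\ell}$.

The set $B$ was fixed before the ballots were drawn. Chernoff bounds therefore show that, except with probability $n^{-11}$, there are

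- at least $M'/2$ good sure candidates,
- at most $2M'$ possible candidates, and
- at most $4\varepsilon M'+k$ bad possible candidates.

Every proposal then has total mass at most $2M'+2k$ and bad mass at most $4\varepsilon M'+3k$. It misses at most $k$ of the mass on sure candidates. Averaging preserves these linear bounds. In particular, a final vector is below $3/4$ on at most $4k$ sure candidates, and $M'/2-4k\ge M'/4$. ∎

### 3.2 Proof of Theorem 3.1

For the slow committee, run Elect$(n,f,\log_2(n/N))$ from the all-ones vector. Step 2 waits for $n-f$ ballots, so it always ends. Here $k=O(L^3\varepsilon f)\le N/100$, and the output is an $(N,O(L^3\varepsilon f))$-jury.

For the fast committee, start from the all-ones vector and run Elect$(M,M/L^4,\log_2(2n/M))$ for $M=n,n/2,\dots,2K$. In each step $M'=M/2$ and $k=O(M/L^5)$. Hence $4\varepsilon M'+3k\le M'/L^4$, as the next step requires. In the last step $k=O(L^3)$ and $\varepsilon K\le2L$, so the result is a $(K,O(L^3))$-jury.

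In both elections, process $i$ is a *member* if its own last final vector has $u_i\ge1/2$. By Lemma 2.5, an $(M,a)$-jury has at most $12M$ members, at least $M/4$ good members, and at most $3a$ bad members. ∎

## 4 Agreement Against Static Adversaries

This section proves Theorem 1.3.

### 4.1 Setup and Algorithm

For a large constant $C_2$, set
$$m=\left\lceil\frac{L^6b^2}{N}\right\rceil,\quad\Gamma=C_2\big(Lb+\sqrt{LNm}\big),\quad\lambda=10\sqrt L,\quad r=n^6,\quad r'=\lceil10^6K\rceil.$$
Then $m=\Theta(L^{12}f^3/n^2)$ and $L\le m\le N$.

A *state* is a pair $(z,\omega)$, with a position $z\in[-n^2,n^2]$ and weights $\omega\in[0,1]^n$. At the start, each process posts its input and waits for $n-f$ inputs. With $v$ their majority, it proposes $(vn^2,\mathbf1)$ and averages.

The protocol then runs *blocks* of $m$ epochs. The final vectors of the averaging that precedes an epoch are its *opening states*. **A process decides $v$ when it accepts an opening state with $z=vn^2$.** It continues to participate after deciding.

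At the start of each block, a process begins fresh copies of both elections and waits only for the slow one. It then runs Algorithm 2 for $t=1,\dots,m$. A view *ends* epoch $t$ if it contains $n-f$ DONE items or at least $K/4$ complete fast walks of that epoch.

> **Algorithm 2: Epoch $t$**, for a process that has accepted its own opening state $(z,\omega)$.
> 1. While the view does not end the epoch, do the following in parallel. Each sign after the first in a walk requires the previous sign to be confirmed.
>    - A slow member posts a *slow walk* of $r$ random signs and then DONE. Every other process posts DONE at once.
>    - A fast member, once elected, posts a *fast walk* of $r'$ random signs.
> 2. Once the view ends the epoch, post STOP and wait until it is confirmed.
> 3. From the current view, compute for each $i$
> $$x_i^t=\mathrm{clip}_\lambda\frac{\text{sum of }i\text{'s slow walk}}{\sqrt r},\qquad y_i^t=\mathrm{clip}_\lambda\frac{\text{sum of }i\text{'s fast walk}}{\sqrt{r'}},$$
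> and let $S=N^{-1/2}\sum_i\omega_ix_i^t+K^{-1/2}\sum_iy_i^t$.
> 4. Propose the position $\mathrm{clip}_{n^2}(16n^2(z+S))$, with weights Filter$(\omega)$ if $t<m$ and $\mathbf1$ if $t=m$. Average.

The filter uses the histories $X_i=(x_i^1,\dots,x_i^t)$ computed by the proposer. Let $H_i$ be $X_iX_i^\top$ with its diagonal set to zero. Note that
$$-\lambda^2I\preceq H_i\preceq X_iX_i^\top\preceq H_i+\lambda^2I.\tag{1}$$

> **Algorithm 3: Filter$(\omega)$.** While $\sum_i\omega_iH_i$ has an eigenvalue above $4\Gamma$:
> 1. Let $u$ be a top unit eigenvector, and let $s_i=\langle X_i,u\rangle^2$.
> 2. Let $T$ be the $b$ indices with the largest $\omega_is_i$, omitting those with $\omega_is_i=0$.
> 3. For $i\in T$, multiply $\omega_i$ by $1-s_i/\max_{j\in T}s_j$.

Ties are broken by a fixed rule. Each iteration sets a positive weight to zero, so the filter terminates.

**Lemma 4.1.** Decisions always agree and equal a good input. Once all good processes have started a block, they finish it in $O(n^7)$ time. If the conclusions of Theorem 3.1 hold, they finish it in $O(mK)$ time.

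*Proof.* Suppose an opening state has $z=vn^2$. All opening states of that epoch are within $n^{-4}$ of it, and always $|S|\le2n\lambda$. Hence all later proposals have position $vn^2$, which gives agreement. If all good inputs are $v$, then every initial proposal already has position $vn^2$.

Suppose all good processes have begun an epoch. Within $O(r)$ time, either some good view ends the epoch or all good processes post DONE. If $K/4$ good fast members have been elected, the same reasoning gives $O(r')$ time. The remaining steps take $O(L)$ time. Summing over epochs and adding the election times proves the lemma. ∎

### 4.2 Regularity Conditions

Fix a block. We first show that all proposers see nearly the same walks.

**Lemma 4.2.** The view of every epoch-$t$ proposal contains all signs of every epoch-$t$ walk, except possibly the last one posted in that walk.

*Proof.* Let the sign $\sigma$ be followed by another sign, whose view is $V$. Then $\sigma$ is confirmed in $V$. The view $V$ does not end the epoch, so it does not contain the proposer's STOP. That STOP is confirmed in the proposal's view, so Lemma 2.4 puts $\sigma$ in that view. ∎

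Let $\tau_t$ be the first moment at which a good process accepts an opening state of epoch $t$, and call that state $(z^t,\omega^t)$. Here epoch $m+1$ is the first epoch of the next block. Good processes draw their epoch-$t$ signs after $\tau_t$.

Define *reference values* $\hat x_i^t$ and $\hat y_i^t$ as in step 3 of Algorithm 2, with the following conventions.

- For good $i$, use the signs drawn before $\tau_{t+1}$ and do not clip.
- For bad $i$, use all its signs and clip.

By Fact 2.1, with high probability no normalized partial sum of a good walk exceeds $\lambda$ in absolute value. Some epoch-$t$ proposal is accepted before $\tau_{t+1}$. Lemma 4.2 therefore gives, for every proposer,
$$|x_i^t-\hat x_i^t|\le n^{-3},\qquad|y_i^t-\hat y_i^t|\le1/\sqrt{r'}.\tag{2}$$
In particular, replacing $X_i$ by $\hat X_i$ changes any sum of the matrices $H_i$ or $X_iX_i^\top$ with weights in $[0,1]$ by $o(1)$ in norm.

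**Lemma 4.3.** With high probability, the following hold for every proposer and every $t\le m$.

- **(R1)** $\|\sum_{i\in G}H_i\|\le\Gamma$.
- **(R2)** $\|\sum_{i\in G}a_iX_iX_i^\top\|\le\Gamma$ for all $a\in[0,1]^G$ with $a(G)\le b$.

*Proof.* It suffices to prove these bounds with $\Gamma/2$ for the reference values at $t=m$, since smaller $t$ give principal submatrices.

For $T\subseteq G$, let $\hat X_T$ be the matrix with rows $\hat X_i$, $i\in T$. For fixed unit vectors $w$ and $u$, the quantity $w^\top\hat X_Tu$ is a sum of signs whose squared coefficients total at most 1. Apply Fact 2.1, with a union bound over $T$ and over $1/4$-nets of sizes $9^{|T|}$ and $9^m$. With high probability,
$$\|\hat X_T\|^2=O(m+|T|L)\quad\text{for all }T\subseteq G.\tag{3}$$
Every $a$ in (R2) is a convex combination of indicators of sets of size at most $b$. Since $m\le\sqrt{Nm}$, this proves (R2).

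For (R1), fix a unit vector $u$. Its quadratic form is
$$2\sum_t\sum_{i\in G}u_t\,\hat x_i^t\sum_{s<t}u_s\hat x_i^s.$$
The innermost sum is known at $\tau_t$, so Fact 2.1 applies. The squared coefficients total at most $4\|\hat X_G\|^2$. At most $12N$ rows are nonzero, so this total is $O(NL)$ by (3). A union bound over a net of size $9^m$ bounds the norm by $O(\sqrt{NLm})$. ∎

Call the block *typical* if (2) and the conclusions of Theorem 3.1 and Lemma 4.3 hold.

### 4.3 The Bad Walks

Let $B'$ be the set of bad slow members. All other bad processes have $X_i=0$. Call $\omega$ *fair* if
$$\sum_{i\in G}(1-\omega_i)\le\sum_{i\in B'}(1-\omega_i).$$

**Lemma 4.4.** In a typical block, every opening state of every epoch $t\le m$ has fair weights $\omega$. Moreover, $\sum_{i\in B'}\omega_i\hat X_i\hat X_i^\top\preceq8\Gamma I$ on the first $t-1$ coordinates.

*Proof.* A fair $\omega$ has lost at most $b$ good weight. Since $b\lambda^2\le\Gamma$, the bounds (R1), (R2) and (1) give
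$$\Big\|\sum_{i\in G}\omega_iH_i\Big\|\le2\Gamma.\tag{4}$$

Consider an iteration of the filter that starts from fair weights. By (4) and (1), $\sum_{i\in B'}\omega_is_i>2\Gamma$. Since $|B'|\le b$, also $\sum_{i\in T}\omega_is_i>2\Gamma$. The good indices of $T$ contribute at most $\Gamma$, by (R2). So the iteration removes more bad weight than good weight, and fairness is preserved.

When the filter stops, (4) and (1) give
$$\sum_{i\in B'}\omega_iX_iX_i^\top\preceq(4\Gamma+2\Gamma+b\lambda^2)I\preceq7\Gamma I.$$
Passing to reference values costs $o(1)$. Both conclusions of the lemma are preserved under convex combinations, and $\mathbf1$ is fair. The lemma follows by induction on $t$. ∎

The filter acts only after an epoch is over. We must therefore also bound what bad processes contribute before they lose weight. Let $\bar\omega_i^t$ be the largest weight of $i$ in an opening state of epoch $t$, and define
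$$E_t=N^{-1/2}\sum_{i\in B'}\bar\omega_i^t\hat x_i^t.$$

**Lemma 4.5.** In a typical block, $\sum_{t=1}^m|E_t|=O(m/L^{1/4})$.

*Proof.* The weights $\bar\omega_i^t$ are nonincreasing for $t\le m$. By Lemma 2.5, they satisfy the matrix bound of Lemma 4.4 with $9\Gamma$. Write $\bar\omega_i^t=\sum_{s=t}^m\Delta_i^s$ with $\Delta_i^s\ge0$, and put $\Delta_i^s=0$ for $s>m$.

For $t<s$, exactly one dyadic interval has $t$ in its left half and $s$ in its right half. For a left half $I\subseteq[m-1]$ with right half $I'$, let $\nu_i^I=\sum_{s\in I'}\Delta_i^s$. Then
$$\bar\omega_i^t=\Delta_i^t+\sum_{I\ni t}\nu_i^I.$$
The terms $\Delta_i^t$ contribute at most $b\lambda$ to $\sqrt N\sum_t|E_t|$.

Since $\nu_i^I\le\bar\omega_i^{\max I+1}$, the matrix bound and Cauchy–Schwarz give
$$\sum_{t\in I}\Big|\sum_{i\in B'}\nu_i^I\hat x_i^t\Big|\le\sqrt{|I|}\cdot\sqrt{9\Gamma\,\nu^I(B')}.$$
Over the left halves of one length, $\sum_I|I|\le m$ and $\sum_I\nu^I(B')\le b$. They therefore contribute at most $3\sqrt{\Gamma mb}$ in total. There are at most $L+1$ lengths, so
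$$\sum_t|E_t|\le\frac{b\lambda}{\sqrt N}+O(L)\sqrt{\frac{\Gamma mb}{N}}.$$
Our choice of $m$ gives $b/\sqrt N\le\sqrt m/L^3$, and hence $\Gamma b/N=O(m/L^{5/2})$. The lemma follows. ∎

### 4.4 The Good Walks

Define
$$g_t=N^{-1/2}\sum_{i\in G}\omega_i^t\hat x_i^t+K^{-1/2}\sum_{i\in G}\hat y_i^t.$$

**Lemma 4.6.** With high probability, $|z^t+g_t|\ge1/8$ for $\Omega(m)$ values of $t$.

*Proof.* The variable $g_t$ is a sum of fair signs with predictable coefficients. Let $V_t$ be the sum of the squared coefficients. In a typical block, $V_t\le24$.

Some view has ended the epoch before $\tau_{t+1}$. If it contains $n-f$ DONE items, then at least $N/4-f\ge N/8$ good slow walks are complete, and fairness gives $V_t\ge(N/8-2b)/N$. Otherwise at least $K/4-O(L^3)$ good fast walks are complete. In both cases, a typical block has $V_t\ge1/16$.

To avoid conditioning on typicality, define $\tilde g_t$ from $g_t$ as follows. Discard all signs from the point at which the squared coefficients would exceed 24. If they total less than $1/16$ at the end, add one independent sign with coefficient 1. Then $\tilde g_t=g_t$ in a typical block, and the squared coefficients of $\tilde g_t$ always total between $1/16$ and $24$.

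Conditionally on the past at $\tau_t$, we have $\mathbb E(z^t+\tilde g_t)^2\ge(z^t)^2+1/16$. Fact 2.1 gives $\mathbb E(z^t+\tilde g_t)^4=O((z^t)^4+1)$. By the Paley–Zygmund inequality, $|z^t+\tilde g_t|\ge1/8$ with conditional probability $\Omega(1)$. Azuma's inequality for the indicators of these events gives the claim, with additional failure probability $e^{-\Omega(m)}$. ∎

### 4.5 Proof of Theorem 1.3

With high probability the block is typical and Lemma 4.6 applies. By Lemma 4.5, only $o(m)$ epochs have $|E_t|>1/32$. So some epoch has both $|z^t+g_t|\ge1/8$ and $|E_t|\le1/32$.

Consider any proposer in this epoch. By (2), the good fast walks in its view differ from their reference values by a total of at most $12K/\sqrt{Kr'}\le0.012$ in $S$. The bad fast members contribute $O(L^3\lambda/\sqrt K)=o(1)$. The errors from slow walks and from differences between opening states are also $o(1)$. Thus
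$$|(z+S)-(z^t+g_t)|\le1/32+0.012+o(1)\le1/16.$$
All proposals therefore have the same position $\pm n^2$, and all good processes decide.

Each block uses fresh coins. Conditionally on the past when its first good process starts it, a block produces a decision with probability $1-O(n^{-10})$. The protocol therefore terminates almost surely. By Lemma 4.1, its expected latency is
$$O(mK)+O(n^7)\sum_{j\ge1}O(n^{-10})^j=O(L^{20}f^3/n^2).\qquad∎$$

## 5 Lower Bound Against Static Adversaries

This section proves Theorem 1.4. Fix a Las Vegas protocol, and set
$$T=\left\lfloor\frac{cf^3}{n^2\ln n}\right\rfloor,\quad h=\lfloor f/2\rfloor,\quad\delta=n^{-2},\quad\rho=\frac f{10n},\quad\eta=\frac\rho4.$$
We may assume $T\ge1$. For small $c$, this implies $h\ge3$ and $e^{-h^2/(2n)}<\delta$.

### 5.1 Runs and Their Values

A *move* of a process delivers a chosen set of messages to it and lets it compute and send. The *outcome* of the move is the finite string of coins used, and $P$ denotes its law. A *configuration* consists of all process states and all messages in transit. We consider only configurations reachable by finitely many moves with outcomes of positive probability.

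Every such configuration occurs with positive probability in an execution without corruptions. Hence all decisions in it agree, and they equal the common input if there is one.

In a *run* from $(C,H)$, the processes outside $H$ move in cyclic order, starting from configuration $C$. Each mover receives all messages in transit to it from outside $H$. After seeing the outcome, the scheduler may *hide* the mover by adding it to $H$.

**Lemma 5.1.** If $|H|\le f$ throughout a run, then almost surely every process that is never hidden decides.

*Proof.* Fix $H^*$ with $|H^*|\le f$. A static adversary can corrupt $H^*$, let these processes flip fair coins, and imitate the schedule leading to $C$ and then the run. If the execution misses $C$, or a process outside $H^*$ is to be hidden, it switches to a lockstep schedule.

The protocol terminates almost surely against this adversary. So the event that the final hidden set is $H^*$ and some other process never decides has probability zero. There are finitely many sets $H^*$. ∎

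Let $\mu_j(C,H)$ be the infimum of the probability of deciding $+1$, over schedulers that hide at most $j$ further processes. In the middle of a run, it also depends on whose turn it is. For $|H|\le h$, define
$$\mathrm{val}(C,H)=\begin{cases}-1&\text{if }\mu_h(C,H)<\delta,\\+1&\text{otherwise.}\end{cases}$$
Both quantities depend only on the processes outside $H$ and the messages among them. If some process has decided $v$ in $C$, then $\mathrm{val}(C,H)=v$ for every $H$.

### 5.2 Biasing Coins with a Static Set

We describe an imaginary scheduler that may *tilt* a move, drawing its outcome from a law $Q$ in place of $P$. Let $\ell_i$ be the product of the ratios $Q(a)/P(a)$ over the past moves of process $i$. The *cost* of an execution is the sum of $\mathrm{KL}(Q\|P)$ over its moves.

**Lemma 5.2.** Suppose a tilting scheduler always keeps every $\ell_i>1-\rho$. Then its execution can be reproduced exactly by an adversary that corrupts each process in advance, independently with probability $\rho$.

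*Proof.* Bad processes follow the protocol, except that a bad process $i$ chooses outcome $a$ with probability
$$\frac{\ell_iQ(a)-(1-\rho)P(a)}{\ell_i-(1-\rho)}.$$
These numbers sum to 1, and the hypothesis makes them nonnegative. By induction, the joint probability of the set $B$ and a finite history $\pi$ is
$$P(\pi)\prod_{i\notin B}(1-\rho)\prod_{i\in B}\big(\ell_i-(1-\rho)\big).$$
Summing over $B$ gives $P(\pi)\prod_i\ell_i$, which is the tilted probability of $\pi$. ∎

Call process $i$ *retired* once $|\ell_i-1|\ge\rho/2$. We never tilt a retired process.

**Lemma 5.3 (Steering).** Let $\mathrm{val}(C,H)=v$. There is a tilting scheduler for the run from $(C,H)$ that keeps every $\ell_i$ in $(1-\rho,2)$ and almost surely reaches a decision or gives up. It has the following properties.

1. If $v=-1$, it never tilts or gives up, and the decision is $-1$ with probability at least $1-\delta$.
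2. If $v=+1$, any decision is $+1$. Let $J$ count the processes that it hides and that were not retired before their last move. It gives up only when $J$ or the number of retired processes reaches $h/3$, and
$$\mathbb E[\text{cost}]+\tfrac\eta2\,\mathbb E[J]\le\ln(1/\delta).$$

*Proof.* Part 1 is the definition of val. For part 2, let $\mu=\mu_j$ be the current value, where $j$ is $h$ minus the number of hidings so far. We give up as stated, so always $j\ge1$. Initially $\mu\ge\delta$.

Consider the next move. Let $\mu_a$ be the value after outcome $a$ if the mover is kept. Let $\mu_\bot$ be the value, with budget $j-1$, if it is hidden. This does not depend on $a$, because a hidden process's pending messages are never delivered in the run. Optimizing over the first choice gives
$$\mu=\mathbb E_P\min(\mu_a,\mu_\bot).$$
Thus $\mu_\bot\ge\mu$, and $Y(a)=\min(\mu_a,\mu_\bot)/\mu$ has mean 1. We choose our action and a factor $W$ by the first case that applies.

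- *The mover is retired.* Do not tilt, hide it, and set $W=1$.
- *$\mu_\bot>(1+\eta)\mu$.* Do not tilt, hide it, and set $W=1+\eta$.
- *Otherwise,* $Y\le1+\eta$. Set $W(a)=Y(a)$ if $Y(a)\ge1-\eta$, and $W(a)=1$ if not. Draw $a$ from $Q(a)=P(a)W(a)/\mathbb E_PW$. Hide the mover exactly when $Y(a)<1-\eta$.

In each case the new value is at least $\mu W>0$, so nobody decides $-1$. Since values are at most 1, the sum of $\ln W$ along the run never exceeds $\ln(1/\delta)$.

In the second case, $\ln W\ge\eta/2$. In the third case, $\mathbb E_PW\ge1+\eta P(\text{hide})\ge1+\eta Q(\text{hide})$, so
$$\mathbb E_Q\ln W=\mathrm{KL}(Q\|P)+\ln\mathbb E_PW\ge\mathrm{KL}(Q\|P)+\tfrac\eta2\,Q(\text{hide}).$$
Summing over the first $k$ moves and letting $k\to\infty$ proves the inequality.

A tilt multiplies $\ell_i$ by a factor in $[1-2\eta,1+\eta]$. Hence $1-\rho<(1-\rho/2)^2\le\ell_i<2$. In particular, the tilted law of the run has bounded density with respect to the untilted law. Lemma 5.1 therefore gives almost sure termination. ∎

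### 5.3 Advancing the Clock

Fix a set of *old* messages that have already been sent. The *flush* of a configuration gives each process one untilted move, in which it receives exactly its undelivered old messages. The $n$ outcomes are independent.

A configuration $C$ is *$v$-valent* if $\mathrm{val}(C,H)=v$ for all $|H|\le h$. It is *bivalent* if it is valent for neither value. Nobody has decided in a bivalent configuration. We call $C$ *$v$-prone* if its flush is $v$-valent with probability at least $\delta$.

**Lemma 5.4.** Suppose $C'$ arises from $C$ by one move, or that $C$ and $C'$ are initial configurations differing in one input. Then they are not prone to opposite values.

*Proof.* Let $p$ be the process that moved or whose input differs. Every other process has the same state and receives the same messages in the two flushes. Their outcomes therefore lie in a common product space.

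Suppose $C$ is $v$-prone and $C'$ is $(-v)$-prone. Project the two corresponding events onto the coordinates other than $p$. Both projections have probability at least $\delta$. By Fact 2.3, they contain points that differ in at most $h-1$ coordinates.

Let $H$ consist of these coordinates and $p$. We obtain a $v$-valent and a $(-v)$-valent configuration that agree on the processes outside $H$ and on the messages among them. They have the same $\mathrm{val}(\cdot,H)$, which is a contradiction. ∎

### 5.4 Proof of Theorem 1.4

The execution has phases $0,\dots,T$, and all events of phase $k$ occur at time $k$. The old messages of a phase are those in transit at its start. Each phase ends with a flush, so all delays are at most 1. If a flush is not bivalent, we give up. After giving up, or after phase $T$, we continue in lockstep.

**Phase 0.** The configuration with all inputs $v$ is $v$-prone and not $(-v)$-prone. Change the inputs from $-1$ to $+1$ one at a time, and take the first configuration that is not $(-1)$-prone. By Lemma 5.4 it is prone to neither value. Its flush is bivalent with probability at least $1-2\delta$.

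**Later phases.** The phase starts in a bivalent configuration $C$. If $C$ is prone to neither value, we flush.

Otherwise $C$ is $v$-prone for some $v$. By bivalence, some $H$ has $\mathrm{val}(C,H)=-v$. Follow Lemma 5.3 from $(C,H)$, giving up if that scheduler gives up or someone decides $v$. A configuration containing the decision $-v$ is not $v$-prone. So, unless we give up, we reach a first configuration that is not $v$-prone. By Lemma 5.4 it is prone to neither value. We stop the run there and flush.

**The probability of giving up.** Failed flushes and wrong decisions have total probability at most $3\delta(T+1)$. By Lemma 5.3 and Markov's inequality, the probability that $J$ reaches $h/3$ in some phase is at most
$$\frac{6T\ln(1/\delta)}{\eta h}=O(c).$$

It remains to count retired processes. Let $\phi(x)=\ln x+1/x-1$, which is nonnegative and vanishes at 1. Under the tilted law, $1/\ell_i$ is a martingale. A move of $i$ therefore raises $\phi(\ell_i)$ by exactly $\mathrm{KL}(Q\|P)$ in expectation. By Lemma 5.3 and Fatou's lemma, at the end
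$$\mathbb E\sum_i\phi(\ell_i)\le T\ln(1/\delta).$$
The function $\phi$ increases away from 1, and $\phi''\ge1/2$ on $[0.9,1.1]$. So every retired process has $\phi(\ell_i)\ge\rho^2/16$. The probability that $h/3$ processes retire is at most
$$\frac{48\,T\ln(1/\delta)}{\rho^2h}=O(c).$$

Finally, implement the scheduler by Lemma 5.2. The random set has more than $f$ members with probability at most $1/10$, and in that case we corrupt nobody and run in lockstep. This is a legal static adversary. For small $c$, with probability at least $1/2$ the configuration after phase $T$ is bivalent, so no process has decided and the latency is at least $T$. ∎
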